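\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\var}{var}
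\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The regularity threshold for the Bernoulli property]{The regularity threshold for the Bernoulli property of subadditive equilibrium states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular a matrix cocycle over a subshift of finite type must be for its ergodic subadditive equilibrium states to be Bernoulli up to a period. Variations of order $\exp(-n/\log^* n)$ suffice, with no bunching, irreducibility or typicality assumption. On the other hand, for each $p>1$, every aperiodic ergodic system of finite entropy is isomorphic to the unique equilibrium state of an $\SL_2(\R)$-cocycle with variations of order $\exp(-n/(\log^* n)^p)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much regularity a matrix cocycle needs for its subadditive equilibrium states to be Bernoulli. An invariant measure is \textit{Bernoulli up to a period} if the system it defines is isomorphic to the product of a Bernoulli shift, possibly trivial, and a cyclic permutation of a finite set. For a totally ergodic measure this is the same as being Bernoulli.

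For additive potentials on a mixing subshift of finite type $(\Sigma,\s)$, the role of regularity is classical. Bowen \cite{Bowen} used the weak Bernoulli criterion of Friedman and Ornstein \cite{FO} to show that equilibrium states of H\"older potentials are Bernoulli. Summable variations are already enough (see \cite{Walters}), whereas every ergodic measure is an equilibrium state of some continuous potential \cite{Ruelle}. Without uniform hyperbolicity one has to allow for periods, as in Sarig's theorem on surface diffeomorphisms \cite{Sarig}.

For the norm and singular value potentials of a cocycle $A\colon\Sigma\to\GL_d(\R)$, the published results ask for much more than H\"older continuity. For locally constant cocycles, the equilibrium states were described by Feng and K\"aenm\"aki \cite{FK} and by Bochi and Morris \cite{BM}. Piraino \cite{Piraino} proved the weak Bernoulli property under strong irreducibility and proximality, and Morris \cite{Morris21} proved it for all totally ergodic equilibrium states.

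Call and Park \cite{CP} moved to fiber-bunched H\"older cocycles, building on \cite{BG,Park}. They proved that the equilibrium state of the norm potential of a strongly bunched irreducible cocycle is Bernoulli if it is totally ergodic, and that the equilibrium states of the singular value potentials of a typical cocycle are Bernoulli. Mohammadpour and Varandas \cite{MV} later obtained $\psi$-mixing for the norm potentials of $1$-typical fiber-bunched cocycles. All of these works rely on a Gibbs property.

We drop the bunching and algebraic hypotheses and locate the regularity at which the Bernoulli property is lost. Write
$$\var_n(A):=\sup\{\|A(x)-A(y)\| : x_j=y_j \text{ for } |j|<n\}.$$
Given a nonincreasing function $\ep\colon\N\to(0,1]$, call a continuous cocycle \textit{$\ep$-regular} if
$$\var_n(A)=O\big(e^{-n\ep(n)}\big).$$
Constant functions $\ep$ give the H\"older cocycles. What matters is the size of $\ep$ along the tower sequence $\tau_0=1$, $\tau_{j+1}=2^{\tau_j}$.

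\begin{thmx}\label{thm: A}
Suppose that
\begin{equation}\label{eq: tower}
\sum_{j}\ep(\tau_j)=\infty\qquad\text{and}\qquad \frac{\ep(\tau_{j+1})}{\ep(\tau_j)}\to1.
\end{equation}
Let $A_i\colon\Sigma\to\GL_{d_i}(\R)$, $1\le i\le q$, be $\ep$-regular cocycles over a subshift of finite type, let $s_i>0$, and let $\Phi=\{\log\vp_n\}$, where
\begin{equation}\label{eq: potential}
\vp_n(x):=\prod_{i=1}^q\|A_i^n(x)\|^{s_i}.
\end{equation}
Then $\Phi$ has at most countably many ergodic equilibrium states. Each of them has measurable local product structure and is Bernoulli up to a period. Those that are totally ergodic are weak Bernoulli.
\end{thmx}

Norm and singular value potentials have the form \eqref{eq: potential}. Since the equilibrium states of typical cocycles are totally ergodic \cite[\S2]{CP}, Theorem \ref{thm: A} contains both parts of the theorem of Call and Park. Our second result shows that once the series in \eqref{eq: tower} converges, no ergodic property beyond ergodicity survives.

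\begin{thmx}\label{thm: B}
Suppose that $\sum_j\ep(\tau_j)<\infty$. Let $t_0>0$, and let $f$ be any ergodic automorphism of finite entropy of a non-atomic Lebesgue space. Then there are a mixing subshift of finite type $\Sigma$, an $\ep$-regular cocycle $A\colon\Sigma\to\SL_2(\R)$ and an invariant measure $\mu$ such that
\begin{enumerate}
\item $(\Sigma,\s,\mu)$ is isomorphic to $f$;
\item $\mu$ is the unique equilibrium state of $\{t\log\|A^n\|\}$ for every $t\ge t_0$.
\end{enumerate}
\end{thmx}

For example, $f$ may be a $K$-automorphism that is not Bernoulli \cite{Ornstein73}. Let $\log^*n:=\min\{j\ge1: n\le\tau_j\}$. Taking $\ep(n)=(\log^*n)^{-p}$ in the two theorems gives the following.

\begin{corx}\label{cor: C}
Let $p\geq0$, and consider all cocycles over mixing subshifts of finite type with
$$\var_n(A)=O\big(\exp(-n/(\log^*n)^p)\big).$$
The totally ergodic equilibrium states of their norm potentials are all Bernoulli if and only if $p\le1$.
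\end{corx}

\begin{rem}
The second condition in \eqref{eq: tower} only excludes functions $\ep$ with abrupt drops. Among functions that satisfy it, Theorems \ref{thm: A} and \ref{thm: B} form an exact dichotomy. We do not treat divergent series with abrupt drops, and we make no claim about finiteness of the set of ergodic equilibrium states or about rates of mixing.
\end{rem}

As in \cite{CP}, we reach the Bernoulli property through measurable local product structure. In place of the Gibbs property we use an upper bound on the total weight of a prefix-free family of words that can be freely concatenated. The idea of concatenating orbit segments along which a cone is preserved comes from Feng and Shmerkin \cite{FS}; see also \cite{Kalinin,CPZ}.

The main difficulty is to find such words below H\"older regularity. The Oseledets theorem bounds the non-uniformity at time $n$ by $e^{o(n)}$, which a H\"older modulus absorbs and ours does not. For equilibrium states we improve $o(n)$ to $o(n\ep(n))$ by proving a rate of convergence for the pressure. For locally constant cocycles, effective bounds on the pressure are due to Morris \cite{Morris16}, and our multiscale argument is in the spirit of the avalanche principle \cite{GS}. Towers appear because a word of length $r$ may need a time exponential in $r$ to recur.

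The closest precedent for Theorem \ref{thm: B} is Bochi's continuous cocycle with an isolated Lyapunov exponent \cite{Bochi25}. Our construction is different. It combines the exchange of Oseledets directions by small shears, as in \cite{Bochi02,BV}, with a hierarchy of counters of the kind used for aperiodic tilings \cite{DRS}.

Section \ref{sec: prelim} fixes notation and proves the bound for prefix-free families. Section \ref{sec: LPS} establishes the product structure, assuming the rate of convergence, and Section \ref{sec: Bernoulli} deduces Theorem \ref{thm: A}. Section \ref{sec: examples} proves Theorem \ref{thm: B}, and Section \ref{sec: rate} proves the rate of convergence.

\section{Preliminaries}\label{sec: prelim}

\subsection{Symbolic dynamical systems}
Throughout, $\Sigma$ is a two-sided subshift of finite type and $\s$ is the left shift. We assume that $\Sigma$ is given by a transition matrix. Recoding to this form shifts the index in $\var_n$ by a constant, which preserves $\ep$-regularity. We write $\cL(n)$ for the admissible words of length $n$, and $[I]=\{x: x_{[0,n)}=I\}$ for $I\in\cL(n)$. Intervals of indices are intervals of integers. A family of words is \textit{prefix-free} if none of its members is a proper initial segment of another.

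Put $\gamma(n):=n\ep(n)$ and $\gamma(0):=0$. Under \eqref{eq: tower} we have $\ep(\tau_j)\ge2^{-j}$ for large $j$, and hence
\begin{equation}\label{eq: gamma}
\gamma(n)\ge n^{3/4}\quad\text{for all large }n.
\end{equation}

\subsection{Matrix cocycles and subadditive thermodynamic formalism}
We write $A^n(x)=A(\s^{n-1}x)\cdots A(x)$. All norms are Euclidean norms or the associated operator norms. If $s=k+u\le d$ with $k$ an integer and $0\le u<1$, the singular value function of a matrix is $\|\wedge^kA\|^{1-u}\|\wedge^{k+1}A\|^{u}$. For $s>d$ it is $\|\wedge^dA\|^{s/d}$. Exterior powers of $\ep$-regular cocycles are $\ep$-regular, so singular value potentials are covered by Theorem \ref{thm: A}.

Outside Section \ref{sec: examples}, we fix $\ep$ and $\Phi$ as in Theorem \ref{thm: A} and put $S:=\sum_is_i$. For a vector $k=(k_1,\dots,k_q)$ with $1\le k_i\le d_i$, we use the notation
$$B_i:=\wedge^{k_i}A_i,\qquad t_i:=s_i/k_i,\qquad \vp^k_n:=\prod_i\|B_i^n\|^{t_i}.$$
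Since $\|\wedge^{j}A\|^{1/j}$ is the geometric mean of the $j$ largest singular values, $\vp_n^k\le\vp_n$. Fix $C_0$ such that, for all $k$, $i$ and $n\geq 1$,
$$\|B_i(x)^{\pm1}\|\le e^{C_0},\qquad \var_n(B_i)\le e^{C_0-\gamma(n)}.$$

For a function $F\ge0$ on $\Sigma$, let $Z_n(F):=\sum_{I\in\cL(n)}\sup_{[I]}F$. Define
$$p(n):=\tfrac1n\log Z_n(\vp_n),\qquad p_k(n):=\tfrac1n\log Z_n(\vp^k_n)\le p(n).$$
The sequence $Z_n(\vp_n)$ is submultiplicative. Thus $p(n)\le p(m)$ when $m$ divides $n$, and $p(n)$ converges to its infimum $P$, the \textit{pressure}. We write
$$\alpha(n):=p(n)-P\ge0.$$
The variational principle \cite{CFH} says that $P$ is the supremum of $h(\mu)+\lim\frac1n\int\log\vp_n\,d\mu$ over invariant probability measures. A measure attaining it is an \textit{equilibrium state}.

\subsection{Ergodic properties of an invariant measure}
Let $\mu$ be an invariant measure on $\Sigma$. Denote by $\mu^-$ and $\mu^+$ the laws of $(x_j)_{j<0}$ and $(x_j)_{j\ge0}$.

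\begin{defn}
The measure $\mu$ has \textit{measurable local product structure} if $\mu\ll\mu^-\times\mu^+$.
\end{defn}

The term is taken from \cite{CP}, but we do not require the factors to be non-atomic. Let $\beta(n)\in[0,1]$ be the total variation distance between the joint law of $(x_j)_{j\le0}$ and $(x_j)_{j\ge n}$ and the product of their laws. The measure is \textit{weak Bernoulli} if $\beta(n)\to0$. We use two classical results.

\begin{prop}[Berbee \cite{Berbee}; see also {\cite[\S4]{Bradley}}]\label{prop: Berbee}
Suppose that $\mu$ is ergodic and $\beta(n)<1$ for some $n$. Then for some $p\ge1$ there is a partition of $\Sigma$, modulo null sets, into $p$ sets that are cyclically permuted by $\s$, such that conditioned on any one of them the process of consecutive $p$-blocks is weak Bernoulli.
\end{prop}

\begin{prop}[Atkinson \cite{Atkinson}]\label{prop: Atkinson}
If $g$ is integrable with zero mean over an ergodic probability-preserving system, then its Birkhoff sums satisfy $\liminf_{n\to\infty}|S_ng|=0$ almost everywhere.
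\end{prop}

\subsection{Loops}
We begin with two facts about products of matrices. In dimension one, $\wedge^2M=0$.

\begin{lem}\label{lem: perturb}
Let $M_c,M'_c$, $a\le c<b$, be matrices, and suppose that $\|M_{c'-1}\cdots M_c\|\le K_c$ whenever $a\le c\le c'\le b$. If $E:=\sum_cK_{c+1}\|M'_c-M_c\|\le1$, then
$$\|M'_{b-1}\cdots M'_a-M_{b-1}\cdots M_a\|\le2K_aE.$$
\end{lem}

\begin{proof}
Expand the product of the matrices $M_c+(M'_c-M_c)$. The term that takes the difference at the set of indices $J$ has norm at most $K_a\prod_{c\in J}K_{c+1}\|M_c'-M_c\|$. The sum over $J\ne\emptyset$ is at most $K_a(e^E-1)$.
\end{proof}

Given $Q\ge1$, we always write $\eta:=1/(50Q^2)$. For a unit vector $v$, call a matrix \textit{$(v,Q)$-adapted} if it is within distance $\eta$ of a matrix $M$ such that
$$\|M\|\le Q,\qquad\|\wedge^2M\|\le\eta,\qquad Mv'=v''$$
for some unit vectors $v',v''$ within distance $\eta$ of $v$.

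\begin{lem}\label{lem: cone}
A product of $m$ matrices that are $(v,Q)$-adapted has norm at least $2^{-m-1}$.
\end{lem}

\begin{proof}
Let $M'$ be adapted, with $M,v',v''$ as above, and let $\|z-v\|\le1/(4Q)$. Put $b:=\langle Mz,v''\rangle$. Then $|b-1|\le Q\|z-v'\|\le0.27$, and
$$\|Mz-bv''\|=\|Mz\wedge Mv'\|\le2\eta.$$
Hence $\|M'z-bv\|\le6\eta$. So $M'z=bz'$, where $b\ge1/2$ and $\|z'-v\|\le9\eta\le1/(4Q)$. Iterate, starting from $z=v$.
\end{proof}

\begin{defn}\label{defn: loop}
A \textit{type} consists of a vector $k$, a number $Q\ge1$, unit vectors $v_i\in\wedge^{k_i}\R^{d_i}$, and an admissible word $W^-W^+$ with $|W^-|=|W^+|=\rho\ge1$. An admissible word $I$ of length $n\ge\rho$ is a \textit{loop} of this type with \textit{weight} $w$ if
\begin{enumerate}
\item $I$ begins with $W^+$ and ends with $W^-$;
\item there are nonzero real numbers $\lambda_i$, with $w=\prod_i|\lambda_i|^{t_i}$, such that $B_i^n(y)/\lambda_i$ is $(v_i,Q)$-adapted for every $i$ and every $y\in\Sigma$ with $y_{[-\rho,n+\rho)}=W^-IW^+$.
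\end{enumerate}
\end{defn}

\begin{lem}\label{lem: loops}
If $\cF$ is a prefix-free family of loops of one type, with weights $w(I)$, then
$$\sum_{I\in\cF}w(I)e^{-|I|P}\le2^S.$$
\end{lem}

\begin{proof}
We may assume that $\cF$ is finite, with lengths at most $L$. Let $J=I_1\cdots I_m$ with $I_j\in\cF$, and let $y$ be the periodic point obtained by repeating $J$. In $y$, each $I_j$ is preceded by $W^-$ and followed by $W^+$. By Lemma \ref{lem: cone},
$$\vp_{|J|}(y)\ge\vp_{|J|}^k(y)\ge2^{-S(m+1)}w(I_1)\cdots w(I_m).$$
Since $\cF$ is prefix-free, distinct $m$-tuples give distinct words $J$. Therefore
$$\Big(2^{-S}\sum_{I\in\cF}w(I)e^{-|I|P}\Big)^m\le2^S\sum_{n\le mL}e^{n\alpha(n)}=e^{o(m)}.$$
Take $m$-th roots and let $m\to\infty$.
\end{proof}

\section{Measurable Local Product Structure}\label{sec: LPS}

The divergence of the series in \eqref{eq: tower} is used only through the next proposition, whose proof is postponed to Section \ref{sec: rate}.

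\begin{prop}\label{prop: rate}
There is an increasing sequence of integers $n_l$ such that
$$\sum_l\frac{\alpha(n_l)}{\ep(n_{l+1}^2)}<\infty.$$
\end{prop}

Fix an ergodic equilibrium state $\mu$. Let $k_i$ be the multiplicity of the top Lyapunov exponent of $A_i$ for $\mu$. Then the top exponent of $B_i=\wedge^{k_i}A_i$ is simple and is $k_i$ times that of $A_i$. Choose measurably a unit vector $v_i(x)$ in the top Oseledets line of $B_i$, and define
$$B_i^n(x)v_i(x)=\lambda_{i,n}(x)v_i(\s^nx),\qquad M_{i,n}:=B_i^n/\lambda_{i,n},\qquad w_n:=\prod_i|\lambda_{i,n}|^{t_i}.$$
Both $M_{i,n}$ and $w_n$ are multiplicative cocycles, and $\|M_{i,1}^{\pm1}\|\le e^{2C_0}$. Since $\mu$ is an equilibrium state,
\begin{equation}\label{eq: equilibrium}
\int\log w_1\,d\mu=P-h(\mu).
\end{equation}

\begin{lem}\label{lem: Pesin}
For $\mu$-almost every $x$ and every $i$, the quantity $\sup_{n\ge0}\log\|M_{i,n}(\s^cx)\|$ is finite for all $c\in\Z$ and is $o(\gamma(|c|))$ as $|c|\to\infty$.
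\end{lem}

\begin{proof}
We first treat $n\le|c|$. Let
$$F_n:=\log(\vp^k_n/w_n)=\sum_it_i\log\|M_{i,n}\|.$$
Each summand is nonnegative, the sequence $F_n$ is subadditive, and $F_n\le Cn$ for a constant $C$. The entropy $H_n$ of the partition into $n$-cylinders satisfies $H_n\ge nh(\mu)$. By Jensen's inequality it also satisfies $H_n+\int\log\vp_n\,d\mu\le np(n)$. With \eqref{eq: equilibrium}, this gives
$$\int F_n\,d\mu\le n\alpha(n).$$

Fix $\zeta>0$ and write $m=n_l$. By the maximal inequality for $\s^m$ and $\s^{-m}$, outside a set of measure $2\alpha(n_l)/(\zeta\ep(n_{l+1}^2))$ we have
\begin{equation}\label{eq: maximal}
\sum_{0\le j<J}F_m(\s^{\pm jm}x)\le\zeta Jm\,\ep(n_{l+1}^2)\quad\text{for all }J\ge1\text{ and both signs.}
\end{equation}
By Proposition \ref{prop: rate} and the Borel--Cantelli lemma, almost every $x$ satisfies \eqref{eq: maximal} for all large $l$.

Let $n_l^2\le|c|<n_{l+1}^2$ and $n\le|c|$. The interval $[c,c+n)$ is a union of blocks $[jm,(j+1)m)$ with $|j|\le2|c|/m$ and at most two shorter pieces. So
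$$F_n(\s^cx)\le6\zeta\gamma(|c|)+2C\sqrt{|c|}.$$
Letting $\zeta\to0$ along a sequence and using \eqref{eq: gamma}, we get
\begin{equation}\label{eq: short times}
\max_{n\le|c|}\log\|M_{i,n}(\s^cx)\|=o(\gamma(|c|)).
\end{equation}

For larger $n$, let $\Pi(x)$ be the projection onto $\R v_i(x)$ along the other Oseledets spaces. Then $\|M_{i,n}(x)\Pi(x)\|=\|\Pi(x)\|$ for all $n$. Since the top exponent is simple, for small $\chi>0$ the function
$$\Gamma(x):=1+\sup_{n\ge0}e^{\chi n}\|M_{i,n}(x)(\mathrm{Id}-\Pi(x))\|$$
is finite almost everywhere. This proves the finiteness assertion.

As $\Pi$ is equivariant and $M_{i,1}^{\pm1}$ is bounded, $\log\Gamma\circ\s-\log\Gamma$ is bounded. The ergodic theorem and recurrence then give $\log\Gamma(\s^cx)=o(|c|)$. So for large $|c|$ and all $n\ge|c|$, the norm $\|M_{i,n}(\s^cx)\|$ differs from $\|\Pi(\s^cx)\|$ by at most $1$. It is therefore at most $\|M_{i,|c|}(\s^cx)\|+2$, and \eqref{eq: short times} applies.
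\end{proof}

Fix a countable dense subset of each unit sphere. Call a type \textit{rational} if $Q$ is an integer and its vectors lie in these subsets. There are countably many rational types.

\begin{lem}\label{lem: returns}
Up to a null set, $\Sigma$ is covered by countably many measurable sets $\Lambda$ with the following property. There are a rational type and $N_\Lambda\in\N$ such that, whenever $n\ge N_\Lambda$ and $x,\s^nx\in\Lambda$, the word $x_{[0,n)}$ is a loop of that type with weight $w_n(x)$.
\end{lem}

\begin{proof}
Fix a small $\chi>0$. For $Q\in\N$, let $\Lambda_Q$ be the set of $x$ such that
$$\|M_{i,n}(\s^cx)\|\le Qe^{\gamma(|c|)/2}\quad\text{and}\quad\|\wedge^2M_{i,n}(x)\|\le Qe^{-\chi n}$$
for all $i$, all $n\ge0$ and all $c\in\Z$. By Lemma \ref{lem: Pesin} and the simplicity of the top exponents, these sets cover almost all of $\Sigma$.

Let $x,\s^nx\in\Lambda_Q$, and let $y$ agree with $x$ on $[-\rho,n+\rho)$. Put $\Delta(c)=\min(c,n-c)$. We apply Lemma \ref{lem: perturb} with
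$$M_c=M_{i,1}(\s^cx),\qquad M'_c=B_i(\s^cy)/\lambda_{i,1}(\s^cx),\qquad K_c=Qe^{\gamma(\Delta(c))/2}.$$
Since $\|M'_c-M_c\|\le e^{C_0}\var_{\rho+\Delta(c+1)}(B_i)$, we have
$$E\le2Qe^{C_0}\sum_{m\ge0}e^{\gamma(m)/2}\var_{\rho+m}(B_i).$$
By \eqref{eq: gamma} and dominated convergence, this bound tends to $0$ as $\rho\to\infty$. Choose $\rho$ so that it is at most $\eta/(2Q)$ for every $i$. Then $B_i^n(y)/\lambda_{i,n}(x)$ is within $\eta$ of $M_{i,n}(x)$.

Choose $N_\Lambda\ge\rho$ with $Qe^{-\chi N_\Lambda}\le\eta$. Split $\Lambda_Q$ into finitely many sets $\Lambda$ on which $x_{[-\rho,\rho)}$ is constant and each $v_i(x)$ stays within $\eta$ of one vector of the dense set. These sets have the required property.
\end{proof}

\begin{prop}\label{prop: LPS}
The measure $\mu$ has measurable local product structure.
\end{prop}

\begin{proof}
Let $\mu_x$ be the conditional measure of $\mu$ given $(x_j)_{j<0}$. On the $\s$-algebra generated by the coordinates $j<n$, the measure $\mu$ has density
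$$L_n(x):=\frac{\mu_x([x_{[0,n)}])}{\mu([x_{[0,n)}])}$$
with respect to $\mu^-\times\mu^+$. Since $1/L_n$ is a nonnegative supermartingale for $\mu$, the sequence $L_n$ converges $\mu$-almost everywhere to some $L_\infty\in(0,\infty]$. The restriction of $\mu$ to $\{L_\infty<\infty\}$ is absolutely continuous with respect to $\mu^-\times\mu^+$; see \cite[\S4.3]{Durrett}. So it suffices to show that $L_\infty<\infty$ almost everywhere on each set $\Lambda$ of positive measure from Lemma \ref{lem: returns}.

Define
$$g(x):=\log w_1(x)-P-\log\mu_x([x_0]),\qquad X_n(x):=\frac{w_n(x)e^{-nP}}{\mu([x_{[0,n)}])}.$$
The function $g$ is integrable, and it has zero mean by \eqref{eq: equilibrium}. The chain rule for conditional probabilities gives
\begin{equation}\label{eq: XL}
X_n=L_ne^{S_ng}.
\end{equation}

Call $n\ge N_\Lambda$ a \textit{return} of $x\in\Lambda$ if $\s^nx\in\Lambda$. Given $R>0$, consider all words $x_{[0,n)}$ for which $x\in\Lambda$, $n$ is a return of $x$, and $X_n(x)>R$. Each such word $I$ is a loop with a weight satisfying $\mu([I])<w(I)e^{-|I|P}/R$. Those with no proper prefix in the collection form a prefix-free family whose cylinders cover all the points concerned. By Lemma \ref{lem: loops},
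$$\mu\{x\in\Lambda: X_n(x)>R\text{ at some return }n\}\le2^S/R.$$
Hence, for almost every $x\in\Lambda$, the sequence $X_n(x)$ is bounded along the returns.

Now apply Proposition \ref{prop: Atkinson} to the first return map of $\Lambda$ and the function induced by $g$, which is integrable with zero mean. Almost every $x\in\Lambda$ has infinitely many returns with $|S_ng(x)|\le1$. By \eqref{eq: XL}, $L_n(x)$ is bounded along these returns, so $L_\infty(x)<\infty$.
\end{proof}

\section{Bernoulli property}\label{sec: Bernoulli}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Let $\mu$ be an ergodic equilibrium state. By Proposition \ref{prop: LPS}, $\mu$ and $\mu^-\times\mu^+$ are not mutually singular. Thus $\beta(1)<1$, and Proposition \ref{prop: Berbee} applies. If $\mu$ is totally ergodic, then $p=1$ and $\mu$ is weak Bernoulli.

In general, by \cite{FO}, the system is a tower of constant height $p$ over a Bernoulli shift of entropy $ph(\mu)$. So is the product of a $p$-cycle with a Bernoulli shift of entropy $h(\mu)$. The two are isomorphic by Ornstein's isomorphism theorem \cite{Ornstein74}.

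It remains to prove countability. For each $\mu$, choose one set $\Lambda$ of positive measure from Lemma \ref{lem: returns}, with its rational type. We use \eqref{eq: XL}, the positivity of $L_\infty$, and the returns with $|S_ng|\le1$. They give $c(\mu)>0$ and a set $\Lambda_\mu\subset\Lambda$ with $\mu(\Lambda_\mu)>c(\mu)$, all of whose points satisfy $X_n>c(\mu)$ at infinitely many returns to $\Lambda$.

Suppose that distinct $\mu_1,\dots,\mu_m$ have been assigned the same type. By the ergodic theorem, for large $N$ there are disjoint sets $\mathcal W_j\subset\cL(N)$ such that
$$\mu_j\{x\in\Lambda_{\mu_j}:x_{[0,N)}\in\mathcal W_j\}>c(\mu_j).$$
As in the last proof, this set is covered by the cylinders of a prefix-free family of loops $I$ that begin with a word of $\mathcal W_j$ and satisfy $w(I)e^{-|I|P}>c(\mu_j)\mu_j([I])$. The union of these $m$ families is prefix-free, so Lemma \ref{lem: loops} gives $\sum_jc(\mu_j)^2\le2^S$. Hence each rational type is assigned to at most countably many measures.
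\end{proof}

\section{Proof of Theorem \ref{thm: B}}\label{sec: examples}

This section is independent of Sections \ref{sec: LPS} and \ref{sec: Bernoulli} and has its own notation. We embed $f$ in a subshift $Y$ whose points can be recognized by sparse local tests. We then build a cocycle whose exponent drops for every measure that fails a test.

Replacing $\ep(n)$ by $\max(\ep(n),n^{-1/2})$ keeps the series convergent and strengthens the conclusion. So we assume $\ep(n)\ge n^{-1/2}$. Let $r_0$ be a large power of $2$, and set
$$r_{j+1}:=2^{r_j/4},\qquad n_j:=r_j^2,\qquad\ell_j:=\lceil n_j\ep(r_j)\rceil\ge r_j.$$
Since $r_{j+2}\ge2^{r_j}$, the sum $\sum_j\ep(r_j)$ is at most twice a tail of $\sum_j\ep(\tau_j)$, and it tends to $0$ as $r_0\to\infty$. We fix $r_0$ so large that
\begin{equation}\label{eq: scales}
\sum_j\ell_j/n_j\le10^{-3},\qquad\ell_{j+1}\ge100n_j,\qquad2n_{j+1}\le2^{\ell_j}.
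\end{equation}

\subsection{The measure}
By Krieger's theorem \cite{Krieger}, $f$ is isomorphic to a minimal, uniquely ergodic subshift $(X,\xi)$ over a finite alphabet $\mathcal D$. This subshift has no periodic points. By the marker lemma \cite[\S10.1]{LM}, there are clopen sets $U_j\subset X$ such that every orbit visits $U_j$ with gaps in $[n_j,2n_j)$.

The times $p$ with $\s^px\in U_j$ are the \textit{$j$-markers} of $x$, and the intervals $[p,p+\ell_j)$ are its \textit{$j$-intervals}. Let $V_j(x)\subset\Z$ be the union of the $i$-intervals with $i\le j$, and let $V(x)=\bigcup_jV_j(x)$. A \textit{component} of a subset of $\Z$ is a maximal interval in it.

By induction, a component of $V_j(x)$ contains at most one $j$-interval and has length at most $2\ell_j$. Indeed, components of $V_{j-1}(x)$ extend a $j$-interval by at most $2\ell_{j-1}$ on each side.

Let $X_0$ be the set of $x$ such that each integer is within $3\ell_j$ of a $j$-marker for only finitely many $j$. This set is invariant, and $\xi(X_0)=1$ by \eqref{eq: scales} and the Borel--Cantelli lemma. For $x\in X_0$, the component of a given integer in $V_j(x)$ is eventually independent of $j$.

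So each component of $V(x)$ has a \textit{level} $j$, the largest index of an interval in it. The component has length in $[\ell_j,2\ell_j]$ and contains exactly one $j$-marker $p$. Its \textit{label} is $p-p'$, where $p'\le p$ is the last $(j+1)$-marker. The label lies in $[0,2n_{j+1})$.

Define $\Psi(x)\in(\mathcal D\times\{\circ,0,1\})^\Z$ as follows. Its first coordinate is $x$. Its second coordinate is the \textit{blank} $\circ$ outside $V(x)$. On each component of $V(x)$, the second coordinate spells the label in binary \textit{digits}, padded with leading zeros.

Let $\Sigma$ be the subshift that forbids $2n_0$ consecutive blanks. It is a mixing subshift of finite type containing $\Psi(X_0)$. The map $\Psi$ is injective and commutes with the shift, so $\mu:=\Psi_*\xi$ is isomorphic to $f$. The frequency of digits under $\mu$ is at most $10^{-3}$.

Let $Y$ be the closure of $\Psi(X_0)$. A \textit{run} of $y\in\Sigma$ is a finite maximal interval of digits. A run has level $j$ if its length is in $[\ell_j,2\ell_j]$.

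\begin{lem}\label{lem: unique}
The only ergodic measure on $Y$ for which blanks have positive frequency is $\mu$.
\end{lem}

\begin{proof}
Such a measure projects to $\xi$. So almost every $y$ has first coordinate $x\in X_0$ and has no infinite interval of digits. We show that $y=\Psi(x)$.

Write $y=\lim\Psi(x^{(n)})$. Then $x^{(n)}\to x$, so for each $j$ the $j$-markers of $x^{(n)}$ converge to those of $x$. In particular, $y$ has digits on $V(x)$. Conversely, a run $G$ of $y$ is a run of $\Psi(x^{(n)})$ for large $n$, and its length determines its level $j$. So $G$ is a component of $V_j(x^{(n)})$ for large $n$, and hence of $V_j(x)$. Thus $y$ and $\Psi(x)$ have the same runs. The labels agree because they depend only on the markers of levels $j$ and $j+1$.
\end{proof}

\subsection{Local tests}
Let $G=[g,g+\ell)$ be a run of $y\in\Sigma$. Its \textit{radius} is $R:=10n_j$ if it has level $j$, and $R:=2\ell$ if it has no level. In both cases $R\ge2\ell$. Its \textit{window} is $[g-R,g+R]$.

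The run is \textit{faulty} if the restriction of $y$ to its window is not a word of $Y$. Runs with no level are faulty. So is any run whose window contains the window of a faulty run.

\begin{lem}\label{lem: tests}
If $y\in\Sigma$ has no faulty run and no infinite interval of digits, then $y\in Y$.
\end{lem}

\begin{proof}
By the definition of $\Sigma$, the point $y$ has runs. Let $G$ be a run of level $j$ starting at $g$. On its window, $y$ agrees with some $\Psi(x)$. Let $p\in G$ be the $j$-marker of $x$, and let $p_-$ be the preceding $j$-marker. There are two cases.

Suppose that $[p_-,p]$ meets a run of $\Psi(x)$ of higher level. That run lies to the left of $G$, and by \eqref{eq: scales} it contains $[g-10n_j,g-2n_j]$. So $y$ has a run of level greater than $j$ containing $g-2n_j$.

Otherwise, $[p_-,p]$ contains no $(j+1)$-marker, and $p_-$ lies in a run of level $j$ inside $[g-3n_j,g)$. This is also a run of $y$. Its label is smaller than that of $G$ by $p-p_-\ge n_j$.

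Labels lie in $[0,2n_{j+1})$, so the second case can be repeated at most $2n_{j+1}/n_j$ times. Hence $y$ has a run of some level $j'>j$ whose starting point is within $6n_{j+1}+2n_j+2\ell_{j'}\le7n_{j'}$ of $g$. Repeating the argument, we find runs of arbitrarily high level $j''$ that start within $8n_{j''}$ of $g$. Their windows exhaust $\Z$, so $y\in Y$.
\end{proof}

Let $\Sigma'$ be the set of $y\in\Sigma$ with infinitely many faulty runs in both directions. This set is invariant, and it is dense because runs of length one are faulty.

For $y\in\Sigma'$, cut $\Z$ immediately after each faulty run. We call the resulting intervals \textit{cells}. Each cell ends with a faulty run and contains no other. A cell of length $m$ is \textit{active} if it contains at most $m/10$ digits.

\begin{lem}\label{lem: cells}
Consider a cell of $y\in\Sigma'$ of length $m$, whose last run $G=[g,g+\ell)$ has radius $R$.
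\begin{enumerate}
\item If $y'\in\Sigma'$ agrees with $y$ within distance $4(m+R)$ of $g$, then it has the same cell.
\item If $m\ge19R$, then the cell is active.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a run of length $\ell'$ and radius $R'$ whose last site is in $[g-m,g)$. If its window does not contain that of $G$, then $R'<m+\ell'+R$. Since $\ell'\le R'/2$, it follows that
\begin{equation}\label{eq: radius}
R'<2(m+R),
\end{equation}
and that its window lies within distance $4(m+R)$ of $g$.

(1) The run $G$ is faulty in $y'$ as well. The runs of $y$ and $y'$ that end in $[g-m,g)$ have the same last sites. Take two such runs with the same last site. If both windows contain that of $G$, then both runs are faulty. Otherwise one of the windows lies where $y$ and $y'$ agree, so the runs coincide and are either both faulty or both not.

(2) The other runs in the cell are not faulty, so they satisfy \eqref{eq: radius}. Their levels $j$ therefore satisfy $n_j\le m$. Two runs of level $j$ that are not faulty start at least $n_j/2$ apart. Otherwise both would lie in one window, and some $x\in X_0$ would have two $j$-markers at distance less than $n_j$. So the cell contains at most $3m/n_j$ such runs, and its number of digits is at most
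$$\ell+\sum_j\frac{3m}{n_j}\,2\ell_j\le\frac m{38}+\frac{6m}{1000}<\frac m{10}.\qedhere$$
\end{proof}

\subsection{The cocycle}
Fix $K\ge1000$. Let $\kappa(y)=2K$ if $y_0$ is a blank and $\kappa(y)=-K$ if it is a digit. Write
$$D(y):=\diag(e^{\kappa(y)},e^{-\kappa(y)}),\qquad U(a):=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad L(b):=\begin{pmatrix}1&0\\b&1\end{pmatrix}.$$
Let $z$ denote the sum of $\kappa$ along a cell of length $m$. Then
\begin{equation}\label{eq: drift}
z\ge1.7Km\ \text{ for an active cell},\qquad|z|\le1.7Km\ \text{ for any other cell}.
\end{equation}

For $y\in\Sigma'$ we define
$$A(y):=U(a(y))\,D(y)\,L(b(y))\,U(u(y)).$$
The numbers $u(y),b(y),a(y)$ vanish except in the following cases, where the cell containing $0$ is active and its last run $G$ has length $\ell$:
\begin{align*}
u(y)&=(1-e^{-z})e^{-z-K\ell}&&\text{if $0$ is the first site of the cell},\\
b(y)&=e^{-K\ell}&&\text{if $0$ is the first site of $G$},\\
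a(y)&=-(1-e^{-z})e^{-K\ell}&&\text{if $0$ is the last site of $G$}.
\end{align*}
With these three values, the product of $A$ along an active cell is
$$U(a)\diag(e^{-K\ell},e^{K\ell})\,L(b)\diag(e^{z+K\ell},e^{-z-K\ell})\,U(u).$$
The factors to the right of $U(a)$ send $e_2=(0,1)$ to $(ue^z,\,bue^{z+2K\ell}+e^{-z})=(-a,1)$. Therefore
\begin{equation}\label{eq: e2}
\text{an active cell fixes $e_2$, and any other cell multiplies it by $e^{-z}$.}
\end{equation}

\begin{lem}\label{lem: modulus}
The map $A$ extends to an $\ep$-regular cocycle $\Sigma\to\SL_2(\R)$. If $y\in\Sigma$ has no faulty run, then $A(y)=D(y)$.
\end{lem}

\begin{proof}
Let $y,y'\in\Sigma'$ agree on $(-n,n)$. Let $m,G,\ell,R,z$ describe the cell of $y$ containing $0$, and use primes for $y'$. If $5(m+R)<n$ or $5(m'+R')<n$, then the two cells coincide by Lemma \ref{lem: cells}(1), and $A(y)=A(y')$.

So assume that both quantities are at least $n$. Then one of the following holds for $y$, and likewise for $y'$.
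\begin{enumerate}
\item[(i)] $R\ge n/100$. If $G$ has level $j$, then $n\le1000n_j$, so
$$\gamma(n)\le\max\{r_j,1000n_j\ep(r_j)\}\le K\ell.$$
If $G$ has no level, then $\gamma(n)\le n\le200\ell$. Either way, $|u(y)|,|b(y)|,|a(y)|\le e^{-\gamma(n)}$.
\item[(ii)] $R<n/100$. Then $m\ge0.19n\ge19R$. The cell is active by Lemma \ref{lem: cells}(2), and $z\ge n$ by \eqref{eq: drift}. In particular $|u(y)|\le e^{-n}$.
\end{enumerate}
Thus $|u(y)|,|u(y')|\le e^{-\gamma(n)}$. The same bound holds for $a$ and $b$ at both points, unless one of the points, say $y$, is in case (ii) with $0\in G$.

In that event, the window of $G$ lies in $(-n,n)$, so $G$ is a faulty run of $y'$ and $G'=G$. Both points are then in case (ii). Hence $b(y)=b(y')$ and
$$|a(y)-a(y')|\le e^{-z}+e^{-z'}\le2e^{-n}.$$
In all cases $\|A(y)-A(y')\|=O(e^{-\gamma(n)})$. Since $\Sigma'$ is dense and $\gamma(n)\to\infty$, the first assertion follows.

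Now let $y$ have no faulty run, and let $y'\in\Sigma'$ agree with $y$ on $(-n,n)$. The window of $G'$ cannot lie in $(-n,n)$. So $5(m'+R')\ge n$, and $y'$ is not in case (ii) with $0\in G'$. Thus $u(y'),b(y'),a(y')$ are at most $e^{-\gamma(n)}$ in absolute value. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: B}]
Let $\lambda(\nu)$ be the top Lyapunov exponent of $A$ for an ergodic measure $\nu$. Points of $Y$ have no faulty runs, so
$$\lambda(\mu)=\int\kappa\,d\mu\ge1.9K.$$
We claim that $\lambda(\nu)\le1.7K$ for every ergodic $\nu\ne\mu$.

Suppose first that $\nu$-almost no point has a faulty run. If blanks had positive frequency, Lemmas \ref{lem: tests} and \ref{lem: unique} would give $\nu=\mu$. So almost every point consists of digits, and $\lambda(\nu)=K$.

Otherwise $\nu(\Sigma')=1$. Take a typical $y$ for which a cell starts at $0$. By \eqref{eq: drift} and \eqref{eq: e2}, we have $\big|\log\|A^n(y)e_2\|\big|\le1.7Kn$ whenever a cell starts at $n>0$. By the Oseledets theorem, $\frac1n\log\|A^n(y)e_2\|$ converges to $\lambda(\nu)$ or to $-\lambda(\nu)$. This proves the claim.

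The subshift $\Sigma$ does not depend on $K$, so we may take $0.2Kt_0>h_{\mathrm{top}}(\Sigma)$. Then $h(\nu)+t\lambda(\nu)<t\lambda(\mu)$ for all $t\ge t_0$ and all ergodic $\nu\ne\mu$. By ergodic decomposition, $\mu$ is the unique equilibrium state.
\end{proof}

\section{Proof of Proposition \ref{prop: rate}}\label{sec: rate}

We return to the notation of Section \ref{sec: prelim} and put $D:=d_1+\dots+d_q$. The proposition will follow by iterating the next lemma.

\begin{lem}\label{lem: step}
There is $c_0\in(0,\frac12)$ with the following property. Let $m_0$ be a sufficiently large power of $2$, and let $m_{j+1}:=2^{m_j^3}$. Then
$$\alpha(m_0)-\alpha(m_D)+m_0^{-1/2}\ge c_0\min\{\alpha(m_0),\ep(m_D)\}.$$
\end{lem}

The idea is that if $\alpha$ barely decreases between two scales, then the words carrying most of the weight have little cancellation. A definite fraction of each such word is then made of loops, and Lemma \ref{lem: loops} forces $\alpha$ itself to be small.

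Put $s:=\max_is_i$, $t:=\min_is_i/d_i$ and $\kappa:=\max\{2s,4800s/t\}$. Let $\delta_0$ be the left side of the inequality in the lemma, and let $p^*:=p(m_0)$. We will show that
\begin{equation}\label{eq: goal}
\kappa^D\delta_0\le2s\,\ep(m_D)\quad\text{implies}\quad\alpha(m_0)\le12\kappa^D\delta_0,
\end{equation}
which proves the lemma. Assume the first inequality. All estimates below hold once $m_0$ exceeds a constant depending only on $\Sigma$, $\Phi$ and $C_0$.

\subsection{Choice of exterior powers}
Let $l$ be the largest integer for which some vector $k$ satisfies
$$\sum_i(k_i-1)=l\qquad\text{and}\qquad p_k(m_{D-l})\ge p^*-\kappa^l\delta_0.$$
The value $l=0$ qualifies, and always $l\le D-1$. Fix such a $k$ and put
$$r:=m_{D-l-1},\quad N:=m_{D-l}=2^{r^3},\quad n:=N/r,\quad\delta:=\kappa^l\delta_0,\quad G:=\frac{\kappa\delta r}{2s}.$$
Let $k+e_i$ denote $k$ with its $i$-th entry increased by one. By the maximality of $l$,
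\begin{equation}\label{eq: pressures}
p(r)\le p^*,\qquad p_k(N)\ge p^*-\delta,\qquad p_{k+e_i}(r)<p^*-\kappa\delta\ \text{ if }k_i<d_i.
\end{equation}
Moreover, $\delta\ge r^{-1/2}$ and
\begin{equation}\label{eq: G}
\sqrt r\le G\le r\ep(N)\le r.
\end{equation}

Let $\cN$ be the set of $x$ such that $\|\wedge^2B_i^r(x)\|>e^{-G}\|B_i^r(x)\|^2$ for some $i$. These are the points at which some singular value gap is small. We show that they carry little weight.

For such $x$ and $i$ we have $k_i<d_i$. Write $a=\|A_i^r(x)\|$ and $b=\|\wedge^{k_i+1}A_i^r(x)\|^{1/(k_i+1)}\le a$. Then
$$\|\wedge^2B_i^r(x)\|=\|\wedge^{k_i-1}A_i^r(x)\|\,\|\wedge^{k_i+1}A_i^r(x)\|\le(ab)^{k_i}.$$
It follows that $\vp_r^k(x)\le e^{sG/2}\big(\vp_r(x)\vp_r^{k+e_i}(x)\big)^{1/2}$. By the Cauchy--Schwarz inequality and \eqref{eq: pressures},
$$Z_r(\vp_r^k\one_\cN)\le q\,e^{sG/2}e^{r(p^*-\kappa\delta/2)}=q\,e^{rp^*-sG/2}.$$
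Hence
\begin{equation}\label{eq: narrow}
Z_r\big(\vp_r^k\exp(\tfrac12sG\one_\cN)\big)\le(q+1)e^{rp^*}.
\end{equation}

\subsection{Words with little cancellation}
For each $I\in\cL(N)$, choose $x=x_I\in[I]$ maximizing $\vp_N^k$. For each $i$, choose a unit vector $v_{i,0}$ at which $B_i^N(x)$ attains its norm. For $0\le j<n$, define unit vectors $v_{i,j+1}$, numbers $\lambda_{i,j}>0$ and matrices $M_{i,j}$ by
$$B_i^r(\s^{jr}x)v_{i,j}=\lambda_{i,j}v_{i,j+1},\qquad M_{i,j}:=B_i^r(\s^{jr}x)/\lambda_{i,j}.$$
Then $\|M_{i,j}\|\ge1$, and
\begin{equation}\label{eq: factor}
\vp_N^k(x_I)=\prod_{j<n}\prod_i\lambda_{i,j}^{t_i}.
\end{equation}
Define
$$H(I):=\sum_{j<n}\Big(\sum_it_i\log\|M_{i,j}\|+\tfrac12sG\one_\cN(\s^{jr}x)\Big).$$
The number $\vp_N^k(x_I)e^{H(I)}$ is the product of the values at the points $\s^{jr}x$ of the function in \eqref{eq: narrow}. So
$$\sum_I\vp_N^k(x_I)e^{H(I)}\le(q+1)^ne^{Np^*}.$$
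Call $I$ \textit{efficient} if $H(I)\le3\delta N$. Since $(q+1)^n\le\frac12e^{2\delta N}$, Markov's inequality and \eqref{eq: pressures} give
\begin{equation}\label{eq: efficient}
\sum_{I\text{ efficient}}\vp_N^k(x_I)\ge\tfrac12e^{N(p^*-\delta)}.
\end{equation}

Fix an efficient word, and put $u_j:=2\sum_i\log\|M_{i,j}\|+G\one_\cN(\s^{jr}x)\geq0$. Whether or not $\s^{jr}x$ lies in $\cN$, we have
\begin{equation}\label{eq: blocks}
\|M_{i,j}\|\le e^{u_j},\qquad\|\wedge^2M_{i,j}\|\le e^{u_j-G}.
\end{equation}
By the choice of $\kappa$,
$$\sum_ju_j\le2H(I)/t\le Gn/400.$$
Call $a\in\{0,\dots,n\}$ \textit{good} if $u_j$ has average at most $G/100$ on every nonempty subinterval of $[0,n)$ of the form $[a,c)$ or $[c,a)$.

The indices that fail on an interval $[a,c)$ can be covered, from left to right, by disjoint intervals on which the average exceeds $G/100$. So there are at most $n/4$ of them. The same holds in the other direction. Thus at least $n/2$ indices are good.

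\subsection{Loops between good indices}
Put $\rho:=r^2$ and $Q:=e^{G/50}$, and fix a minimal $\eta$-net in each unit sphere. We assign a type to every index $a$. It consists of $k$, $Q$, the word $x_{[ar-\rho,ar+\rho)}$, and points of the nets within $\eta$ of the vectors $v_{i,a}$. By \eqref{eq: G}, the number $T$ of possible types is at most $e^{Cr^2}$, with $C$ independent of $m_0$.

\begin{lem}\label{lem: good loops}
If $a$ and $b$ are good indices of the same type and $b-a\ge r$, then $x_{[ar,br)}$ is a loop of that type with weight $\prod_{a\le j<b}\prod_i\lambda_{i,j}^{t_i}$.
\end{lem}

\begin{proof}
Condition (1) of Definition \ref{defn: loop} is clear. For (2), fix $i$ and drop it from the notation. Write $M[c,c'):=M_{c'-1}\cdots M_c$ and $\Delta(c):=\min(c-a,b-c)$. Since $a$ and $b$ are good, for $a\le c\le c'\le b$ we have
\begin{equation}\label{eq: sums}
\sum_{c\le j<c'}u_j\le\frac G{100}\min(c'-a,b-c)\le\frac G{100}\big(\Delta(c)+c'-c\big).
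\end{equation}

Let $z$ be a unit vector and let $z_j=M[c,j)z$. The component of $z_j$ orthogonal to $v_j$ has norm $\|z_j\wedge v_j\|\le\|\wedge^2M[c,j)\|$. As $M_jv_j=v_{j+1}$,
$$\|z_{j+1}\|\le\|z_j\|+\|M_j\|\,\|\wedge^2M[c,j)\|.$$
Summing, and using \eqref{eq: blocks} and \eqref{eq: sums}, we get
$$\|M[c,c')\|\le1+\sum_{m\ge0}\exp\Big(\frac G{100}(\Delta(c)+m+1)-Gm\Big)\le e^{G(\Delta(c)+1)/50}=:K_c.$$
In particular $\|M[a,b)\|\le Q$. Also $M[a,b)v_a=v_b$, and $\|\wedge^2M[a,b)\|\le e^{-0.99G(b-a)}\le\eta$.

Now let $y$ agree with $x$ on $[ar-\rho,br+\rho)$, and put $M'_j:=B^r(\s^{jr}y)/\lambda_j$. At each of the $r$ sites of the $j$-th block, the values of $B$ along the two orbits differ by at most $\var_m(B)$, where $m=r(r+\Delta(j+1)-1)\le N$. By \eqref{eq: G}, $\gamma(m)\ge Gm/r$. Telescoping gives
$$\|M_j'-M_j\|\le re^{2C_0r}e^{-G(r+\Delta(j+1)-1)}.$$
Since $G\ge\sqrt r$, the sum in Lemma \ref{lem: perturb} satisfies
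$$E\le4r\exp\big(2C_0r-G(r-2)\big)\le e^{-Gr/2}\le\frac\eta{2Q}.$$
So $M'_{b-1}\cdots M'_a$ is within $\eta$ of $M[a,b)$, and it is adapted.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Lemma \ref{lem: step}]
We decompose each efficient word. Let $a_1$ be its first good index, and let $b_1$ be the last good index of the same type. Let $a_2$ be the first good index after $b_1$, and continue in this way. No type is used twice, so we obtain at most $T$ disjoint intervals $[a_j,b_j]$, and they cover the good indices.

Discard the intervals with $b_j-a_j<r$. For the remaining ones,
$$\sum(b_j-a_j)\ge n/2-Tr\ge n/4.$$
By Lemma \ref{lem: good loops}, they correspond to disjoint loops of total length $L\ge N/4$. Call the list of their endpoints and types the \textit{pattern} of the word. There are at most $((n+1)^2T+1)^T$ patterns.

Fix a pattern, and sum \eqref{eq: factor} over the efficient words with this pattern. On each loop interval, bound the corresponding factor by the largest weight with which that subword arises there. Words of a fixed length $m$ form a prefix-free family, so by Lemma \ref{lem: loops} these weights sum to at most $2^Se^{mP}$. On each remaining block of length $r$, bound the factor by the supremum of $\vp_r^k$ over its cylinder. These suprema sum to at most $e^{rp^*}$. The pattern therefore contributes at most
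$$2^{ST}e^{LP+(N-L)p^*}\le2^{ST}e^{N(p^*-\alpha(m_0)/4)}.$$

Since $T\le e^{Cr^2}$, $N=2^{r^3}$ and $\delta\ge r^{-1/2}$, the number of patterns multiplied by $2^{ST}$ is at most $e^{\delta N}$. Comparing with \eqref{eq: efficient}, we find
$$\tfrac12e^{N(p^*-\delta)}\le e^{N(p^*+\delta-\alpha(m_0)/4)}.$$
Hence $\alpha(m_0)\le12\delta\le12\kappa^D\delta_0$, which proves \eqref{eq: goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: rate}]
Let $n_0$ be a large power of $2$, and let $n_{l+1}$ be the number $m_D$ obtained from $m_0=n_l$. Put $\ep_l:=\ep(n_{l+1}^2)$. The increments of $\log^*(n_{l}^2)$ are bounded. Since $\ep$ is nonincreasing, \eqref{eq: tower} gives
$$\sum_l\ep_l=\infty,\qquad\ep_{l+1}/\ep_l\to1.$$
Let $b_l:=\alpha(n_l)+n_l^{-1/4}$. By Lemma \ref{lem: step},
$$b_l-b_{l+1}\ge c_0\min\{\alpha(n_l),\ep_l\}+\tfrac12n_l^{-1/4}\ge c_0\min\{b_l,\ep_l\}.$$
As $b_l>0$ and $\sum_l\ep_l=\infty$, we have $b_l\le\ep_l$ for infinitely many $l$. Choose such an index $l_0$ beyond which $\ep_{l+1}\ge(1-c_0/2)\ep_l$.

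If $l\ge l_0$ and $b_l\le\ep_l$, then $b_{l+1}\le(1-c_0)b_l\le\ep_{l+1}$. By induction,
$$\frac{\alpha(n_l)}{\ep_l}\le\frac{b_l}{\ep_l}\le\Big(\frac{1-c_0}{1-c_0/2}\Big)^{l-l_0}\qquad\text{for all }l\ge l_0,$$
and the series converges.
\end{proof}

\end{document}
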